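\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\renewcommand{\epsilon}{\varepsilon}

\title[The Oxtoby--Ulam Theorem for Flows]{Cross Sections and the Oxtoby--Ulam Theorem for Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continuous flows that preserve a nonatomic measure of full support on a closed connected manifold.
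We prove that in every dimension $n\geq 3$, $n\neq 4$, the generic such flow is ergodic, and in fact weakly mixing.
This is the continuous-time version of the theorem of Oxtoby and Ulam.
The perturbations are made inside local cross sections, which need not be manifolds.
As a step, we show that in these dimensions every flow is a limit of flows whose cross sections are manifolds.
In dimension four we obtain generic weak mixing in the closure of the flows with this property.
\end{abstract}
\maketitle

\section{Introduction}

Birkhoff and Hopf expected ergodicity to be the general case among conservative systems.
For discrete time, Oxtoby and Ulam \cite{OU} proved it: on a compact connected manifold of dimension at least two, the generic measure preserving homeomorphism is ergodic.
Katok and Stepin \cite{KS} added weak mixing; see \cite{AP} for an account of this theory.
For continuous time, which is the setting of the ergodic hypothesis, Oxtoby and Ulam showed that ergodic flows \emph{exist} in dimension at least three.
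Their theorem does not say whether such flows are generic.

This article answers that question in every dimension except four.
Let $(M,\dist)$ be a closed connected topological manifold of dimension $n\geq 3$.
A finite Borel measure is called \emph{good} if it has no atoms and is positive on nonempty open sets.
Given a good probability measure $\lambda$ on $M$, let $\F(M,\lambda)$ be the set of all continuous flows preserving $\lambda$, with or without singular points.
It is a complete metric space for the distance
\[
 D(\phi,\psi)=\sup\{\dist(\phi_t(x),\psi_t(x)):x\in M,\ |t|\leq 1\}.
\]
In Theorem \ref{main} we prove:
\begin{quote}
\emph{If $n\neq 4$, the weakly mixing flows form a dense $G_\delta$ subset of $\F(M,\lambda)$.}
\end{quote}
If $n=4$ we prove the same inside the closure of the flows whose local cross sections are manifolds.
This closure contains every $C^1$ flow preserving $\lambda$, but we do not know whether it is all of $\F(M,\lambda)$.
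The bound $n\geq 3$ is needed, as no flow on the two-sphere has a dense orbit.

We use local cross sections in the formalism of Artigue \cite{Ar}, who constructed fields of cross sections for flows on compact metric spaces, extending the sections of Whitney \cite{W33}.
In his dictionary, the cross section $H_\rho(x)$ of a flow takes the place of the ball $B_\rho(x)$ of a homeomorphism.
Cross sections play a similar role when we adapt the strategy of Oxtoby and Ulam, which can be put as follows.
\begin{enumerate}
\item Close up a well distributed pseudo-orbit, using homeomorphisms supported in small balls.
\item Move almost all of the measure onto the periodic orbit obtained, or next to it.
\item Apply the theorem of Baire.
\end{enumerate}
For a flow, the first step becomes: cut along cross sections and glue back by small homeomorphisms.

Two obstacles appear.
First, for $n\geq 4$ a cross section need not be a manifold, see \cite{Bing,CO}.
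It may then fail to be homogeneous, and the required homeomorphisms may not exist.
This cannot be repaired locally, because the sections along an orbit are locally homeomorphic to each other.
We deal with it by replacing all the sections at once by manifolds, using the resolutions of Quinn \cite{Q1,Q3}.
Second, there is no cross section through a singular point, and the singular set may separate $M$ into many invariant pieces.
We join these pieces by slow tubes.

As far as we know, the earlier results of this kind for flows concern more regular flows and weaker properties.
Bessa \cite{Be} proved that $C^1$-generic incompressible flows are topologically mixing.
Bessa, Torres and Varandas \cite{BTV} obtained $C^0$-generic transitivity for incompressible flows of Lipschitz vector fields.
Smooth Bernoulli flows were constructed in \cite{HPT}.
Systems of disjoint cross sections go back to Bowen and Walters \cite{BW}.
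Regluing along sections is the insertion of a plug, which Edtmair and Seyfaddini \cite{ES} used for topological volume preserving flows in dimension three.

In Section \ref{secCS} we show how to cut and reglue an arbitrary flow.
In Section \ref{secMP} we use this construction to create closed orbits and invariant measures, and we prove the main theorem.

\section{Cross sections}
\label{secCS}

No invariant measure is used in this section.
In Section \ref{secFields} we select a complete system of cross sections.
In Section \ref{secRes} we recall what we need about resolutions, and in Section \ref{secResFlow} we resolve the flow outside the chosen sections.
The main result is Theorem \ref{thmGlue}, in Section \ref{secGlue}.

We fix a flow $\phi$ on $M$.
Its set of singular points is $Z=Z(\phi)$, and $O=O(\phi)=M\setminus Z$.
A \emph{majorant} on a metric space is a positive continuous function $\eta$.
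Two points $x,y$ are \emph{$\eta$-close} if $\dist(x,y)<\min\{\eta(x),\eta(y)\}$, and two maps are $\eta$-close if their values are.
Manifolds have no boundary unless we say otherwise.

\subsection{Fields of cross sections}
\label{secFields}

\begin{df}
A set $S\subset O$ is a \emph{cross section} of time $\tau>0$ if $(t,x)\mapsto\phi_t(x)$ is an open embedding of $(-\tau,\tau)\times S$ in $M$.
Its image is the \emph{flow box} of $S$.
We use the same words for local flows.
\end{df}

Let us recall the construction of \cite{W33,Ar}.
Given a compact set $Y\subset O$, take $\hat t>0$ with $\phi_{\hat t}(x)\neq x$ for all $x\in Y$, and consider the topological 1-form
\[
 \omega_x(y)=\int_0^{\hat t}\big[\dist(x,\phi_s(y))-\dist(x,\phi_s(x))\big]\,ds.
\]
Its derivative along the orbit of $y$ is $\dist(x,\phi_{\hat t}(y))-\dist(x,y)$, which is positive for $y$ near $x$.
Hence, for small $\rho$, the sets
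\[
 H_\rho(x)=\{y:\dist(x,y)<\rho,\ \omega_x(y)=0\},\qquad x\in Y,
\]
form a field of cross sections.
Thus every point of $O$ lies in a cross section.

If $S$ is a cross section then $S\times\R$ is a manifold.
So $S$ is locally compact, locally connected and of dimension $n-1$.

\begin{df}
A flow is \emph{tame} if its cross sections are manifolds.
\end{df}

It is enough to check this for one section through each point of $O$.
Flows of class $C^1$ are tame, and tameness is preserved by conjugacies and time changes.
If $n=3$ every flow is tame \cite{W38,CO}.
From now on we assume:
\begin{equation}
\tag{H}
n\geq 5,\quad\text{or}\quad \phi\text{ is tame.}
\end{equation}

\begin{lem}
\label{lemSystem}
There are countably many cross sections $S_i$, of times $\tau_i$, and compact sets $\Sigma_i\subset K_i^0\subset K_i\subset S_i$, each contained in the interior of the next relative to $S_i$, such that:
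\begin{enumerate}
\item the flow boxes $X_i$ of the $S_i$ have disjoint compact closures in $O$ and form a locally finite family in $O$,
\item for every $x\in O$ there are $i$ and $|t|<1$ with $\phi_t(x)\in\inte\Sigma_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Take cross sections $T_1,T_2,\dots$ of times less than $1/2$ whose flow boxes are relatively compact and locally finite in $O$.
We may take them with compact subsets $T_k'\subset T_k$ such that the parts of the boxes over the $T_k'$ cover $O$.

Suppose that $T_1,\dots,T_{k-1}$ have been replaced by finitely many sections with disjoint compact closures, each closure lying in a larger cross section.
An orbit meets these closures at isolated times.
So each point of $T_k'$ has a compact neighborhood in $T_k$ whose image by $\phi_t$ misses them, for $t$ in some interval of small times.
Cover $T_k'$ by the interiors of finitely many such neighborhoods and push them by different such times.
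These sections replace $T_k$, and they lie in its flow box.

This defines the $S_i$.
Now take the $\Sigma_i$ large enough and the $\tau_i$ small enough.
\end{proof}

We put $\Sigma=\bigcup\Sigma_i$, $K=\bigcup K_i$ and $\Omega=O\setminus\Sigma$.
The flow induces a local flow on the open set $\Omega$.
Its orbits, called \emph{$\Omega$-orbits}, are open segments of time length less than $2$ with both ends in $\Sigma$.

\subsection{Resolutions}
\label{secRes}

A map is \emph{cell-like} if it is proper and onto and its fibers have the shape of a point.
Preimages of connected open sets by such a map are connected.
A \emph{resolution} of a space $X$ is a cell-like map from a manifold to $X$.
A finite dimensional metric space with a resolution is an ANR homology manifold of the same dimension.
See \cite{Dav} for these facts.
We need the following results.

\begin{thm}
\label{thmTop}
\begin{enumerate}
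\item[]
\item \textup{(Quinn \cite[\S 3.2]{Q1}, \cite[\S 2.6]{Q3})}
If $X\times\R$ is a manifold and $\dim X\geq 4$, then $X$ has a resolution.
\item \textup{(Quinn, ibid.)}
Let $r_1\colon N_1\to X$ and $r_2\colon N_2\to X$ be resolutions of a metric space of finite dimension at least $4$.
For every majorant $\eta$ on $X$ there is a homeomorphism $h\colon N_1\to N_2$ such that $r_2h$ is $\eta$-close to $r_1$.
\item \textup{(Siebenmann \cite{Si})}
A cell-like map between manifolds of the same dimension, at least $5$, is $\eta$-close to a homeomorphism for every majorant $\eta$.
\item \textup{(Edwards and Kirby \cite{EK})}
Let $U$ be an open neighborhood of a compact set $L$ in a manifold $X$, and let $\epsilon>0$.
There is $\delta>0$ such that every embedding $U\to X$ that is $\delta$-close to the inclusion coincides on $L$ with a homeomorphism of $X$ that is $\epsilon$-close to the identity.
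\end{enumerate}
\end{thm}

In the next two lemmas $S$ is a cross section and $n\geq 5$.

\begin{lem}
\label{lemExt}
Every resolution $r_U\colon N_U\to U$ of an open set $U\subset S$ is the restriction of a resolution of $S$.
\end{lem}

\begin{proof}
Let $r\colon N\to S$ be any resolution.
By Theorem \ref{thmTop}(2) there is a homeomorphism $h\colon r^{-1}(U)\to N_U$ with $r_Uh$ as close to $r$ as we wish, for a majorant on $U$ that tends to zero at the frontier of $U$.
Define $r'=r_Uh$ on $r^{-1}(U)$ and $r'=r$ elsewhere.
Then $r'$ is continuous and proper.
Each of its fibers is homeomorphic to a fiber of $r$ or of $r_U$.
So $r'$ is a resolution, and $h$ identifies its part over $U$ with $r_U$.
\end{proof}

\begin{lem}
\label{lemRel}
Let $r^\pm\colon N^\pm\to S$ be resolutions and let $A,B\subset S$ be compact sets with $A\subset\inte B$.
Let $\kappa$ be a homeomorphism between the parts of $N^-$ and $N^+$ over $S\setminus A$, with $r^+\kappa=r^-$.
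Then for every $\delta>0$ there is a homeomorphism $g\colon N^-\to N^+$, equal to $\kappa$ over $S\setminus B$, such that $r^+g$ is $\delta$-close to $r^-$.
\end{lem}

\begin{proof}
Let $S'$ be the quotient of $N^-$ in which each fiber over $A$ is collapsed to a point.
It is metrizable and finite dimensional, being the union of $A$ and a manifold.
Through $\kappa$ it is also the corresponding quotient of $N^+$.
The two projections $q^\pm\colon N^\pm\to S'$ are resolutions, and they are homeomorphisms outside $A$.

Let $W\subset S'$ be the part over $\inte B$.
Apply Theorem \ref{thmTop}(2) over $W$, with a small majorant that tends to zero at the frontier of $W$.
As this frontier misses $A$, the homeomorphism obtained extends by $\kappa$ to a homeomorphism $N^-\to N^+$.
\end{proof}

\subsection{Resolving the flow}
\label{secResFlow}

Since the $\Omega$-orbits do not recur, the sections in $\Omega$ can be resolved in a coherent way.

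\begin{prop}
\label{propResolve}
There are an $n$-manifold $\hat\Omega$, a local flow $\hat\phi$ on it, and a cell-like map $\pi\colon\hat\Omega\to\Omega$ such that:
\begin{enumerate}
\item $\hat\phi_t(z)$ is defined as long as the orbit of $\pi(z)$ stays in $\Omega$, and $\pi\hat\phi_t=\phi_t\pi$,
\item the preimage of every cross section contained in $\Omega$ is an $(n-1)$-manifold.
\end{enumerate}
\end{prop}

\begin{proof}
If $\phi$ is tame we take $\hat\Omega=\Omega$ and $\pi$ the identity.
Assume that $n\geq 5$.

Every $x\in\Omega$ lies in a cross section $T\subset\Omega$ that meets each $\Omega$-orbit at most once.
Indeed, take $t_0>0$ with $\phi_{t_0}(x)\in\inte\Sigma_i$ for some $i$, and smaller than the period if $x$ is periodic.
The orbits starting near $x$ reach $\Sigma$ at a time close to $t_0$.
If $T$ is small they do not return to $T$ before that.

Choose such sections $T_1,T_2,\dots$ so that every $\Omega$-orbit meets one of them.
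Let $V_k$ be the union of the $\Omega$-orbits through $T_k$.
The flow identifies $V_k$ with the open set $\{(x,t):x\in T_k,\ t\in I(x)\}$ of $T_k\times\R$, where $I(x)$ is the time interval of the $\Omega$-orbit of $x$.

Suppose that $\pi$ and $\hat\phi$ have been constructed over $V=V_1\cup\dots\cup V_{k-1}$.
Then $\pi$ restricts to a resolution of $T_k\cap V$.
By Lemma \ref{lemExt} it extends to a resolution $r\colon N\to T_k$.
Over $V_k$ we put the manifold
\[
 \{(z,t)\in N\times\R: t\in I(r(z))\},\qquad \pi(z,t)=\phi_t(r(z)),
\]
with the translation flow.
The set $V\cap V_k$ is the union of the $\Omega$-orbits through $T_k\cap V$.
So the flow identifies the two constructions over it, and we glue them along this open set.

The result is Hausdorff and $\pi$ is cell-like, since both properties can be checked locally over $\Omega$.
Item (2) holds because every cross section is locally carried by the flow onto an open subset of some $T_k$.
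The union over all $k$ is the required manifold.
\end{proof}

\subsection{Regluing}
\label{secGlue}

The two open halves of the box $X_i$, before and after $S_i$, lie in $\Omega$.
Their preimages in $\hat\Omega$ are products
\[
 N_i^-\times(-\tau_i,0),\qquad N_i^+\times(0,\tau_i),\qquad \pi(z,t)=\phi_t(r_i^\pm(z)),
\]
where $r_i^\pm\colon N_i^\pm\to S_i$ are resolutions.
Over $S_i\setminus\Sigma_i$ the flow $\hat\phi$ passes from the first half to the second.
It defines there a homeomorphism $\kappa_i$ with $r_i^+\kappa_i=r_i^-$.

\begin{df}
A \emph{gluing} $g$ is a family of homeomorphisms $g_i\colon N_i^-\to N_i^+$ with $g_i=\kappa_i$ over $S_i\setminus K_i$.
It has \emph{size less than} $(\delta_i)$ if $r_i^+g_i$ is $\delta_i$-close to $r_i^-$ for all $i$.
\end{df}

\begin{rmk}
\label{rmkGluing}
There are gluings of arbitrarily small size with $g_i=\kappa_i$ over $S_i\setminus K_i^0$.
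This follows from Lemma \ref{lemRel}.
In the tame case the identity will do.
\end{rmk}

Given a gluing, we cut along $K$ and join the two halves of each box by $g_i$.
Precisely, let $O_g$ be the union of $\pi^{-1}(O\setminus K)$ and the products $N_i^-\times(-\tau_i,\tau_i)$.
A point $(z,t)$ of such a product is identified with $(z,t)$ if $t<0$, and with $(g_i(z),t)$ if $t>0$.
If $t=0$ and $r_i^-(z)\notin K_i$, it is identified with the point of $\hat\Omega$ lying between these two half orbits.

Then $O_g$ is a manifold with a local flow $\phi^g$ whose cross sections are manifolds.
We extend $\pi$ to $O_g$ by $\pi(z,0)=r_i^-(z)$.
This map is discontinuous.
It sends an orbit of $\phi^g$ to a path that follows $\phi$, except for a jump inside $K_i$ each time it crosses $K_i$.

\begin{thm}
\label{thmGlue}
For every $\epsilon>0$ there are $\delta_i>0$ with the following property.
If $g$ is a gluing of size less than $(\delta_i)$, there is a homeomorphism $\Theta\colon O_g\to O$ such that:
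\begin{enumerate}
\item $\Theta(z)$ and $\pi(z)$ are $\epsilon$-close and lie in the same component of $O$,
\item $\psi_t=\Theta\phi^g_t\Theta^{-1}$, extended by the identity on $Z$, is a tame flow on $M$ with $D(\phi,\psi)<\epsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1.}
We claim that there are a majorant $\eta$ on $O$ and numbers $\delta_i$ with the following property.
Let $x\in O$ and $|t|\leq 1$.
Consider a path that starts $\eta$-close to $x$ and follows $\phi$ for time $t$, with a jump smaller than $\delta_i$ at each crossing of $K_i$.
Then the path stays in a compact subset of $O$.
Moreover, every point $\eta$-close to its end is within $\min\{\epsilon/2,\dist(x,Z)\}$ of $\phi_t(x)$.

Cover $O$ by a locally finite family of compact sets $Y_k$.
The sets $\phi_{[-1,1]}(Y_k)$ have compact neighborhoods in $O$ that also form a locally finite family.
Each neighborhood meets finitely many boxes, and crossing $X_i$ takes time $2\tau_i$.
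So the number of jumps of a path inside it is bounded.
By uniform continuity the claim holds for $x\in Y_k$, provided that $\eta$ is small on this neighborhood and the corresponding $\delta_i$ are small.
Each $\delta_i$, and $\eta$ on each compact set, is subject to finitely many of these conditions.
This proves the claim.
We also require that $\eta<\epsilon$ and that $\eta$-close points lie in the same component of $O$.

\emph{Step 2.}
We show that, after reducing the $\delta_i$, there is a homeomorphism $\Theta$ that is $\eta$-close to $\pi$.
Choose a compact neighborhood $L_i$ of $K_i$ in $X_i$.
Choose a compact neighborhood $L_i'$ of the frontier of $L_i$, and an open set $U_i\supset L_i'$ with compact closure in $X_i\setminus K_i$.
These choices do not depend on $g$.

The maps
\[
 \pi\colon\pi^{-1}(O\setminus K)\to O\setminus K,\qquad
 p_i\colon N_i^-\times(-\tau_i,\tau_i)\to X_i,\quad p_i(z,t)=\phi_t(r_i^-(z)),
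\]
are cell-like.
By Theorem \ref{thmTop}(3) they can be approximated by homeomorphisms $H$ and $H_i$; in the tame case they are homeomorphisms already.
Also, $p_i$ is uniformly close to $\pi$ if $\delta_i$ is small.
Therefore $HH_i^{-1}$ is defined on $U_i$ and is as close to the inclusion as we wish.
By Theorem \ref{thmTop}(4) it coincides on $L_i'$ with a homeomorphism $e_i$ of $X_i$ close to the identity.

Define $\Theta=e_iH_i$ on $H_i^{-1}(L_i)$ and $\Theta=H$ on the remaining points.
The two formulas agree on $H_i^{-1}(L_i')$, so $\Theta$ is a local homeomorphism.
All these maps are close to $\pi$.
Hence, if $y\in L_i$, any preimage of $y$ by $\Theta$ or by $e_iH_i$ lies in $H_i^{-1}(L_i\cup L_i')$, where $\Theta=e_iH_i$.
If $y$ lies in no $L_i$, any preimage of $y$ by $\Theta$ or by $H$ lies outside the sets $H_i^{-1}(L_i\setminus L_i')$, and there $\Theta=H$.
In both cases $y$ has exactly one preimage.
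So $\Theta$ is a homeomorphism.

\emph{Step 3.}
Preimages of compact sets by $\pi$ are relatively compact, so Step 1 shows that $\phi^g$ is complete.
It also gives
\[
 \dist(\psi_t(x),\phi_t(x))\leq\min\{\epsilon/2,\dist(x,Z)\},\qquad x\in O,\ |t|\leq 1.
\]
Thus $\psi$ is continuous at the points of $Z$, and $D(\phi,\psi)<\epsilon$.
\end{proof}

\begin{cor}
If $n\neq 4$, every flow on $M$ is a limit of tame flows with the same singular points.
\end{cor}

\begin{proof}
Combine Remark \ref{rmkGluing} and Theorem \ref{thmGlue}.
\end{proof}

\section{Measure preserving flows}
\label{secMP}

In Section \ref{secMove} we move measures on a resolved cross section.
In Section \ref{secClosed} we choose a gluing that creates prescribed closed orbits and a good invariant measure.
The singular points are treated in Section \ref{secSing}, and the main theorem is proved in Section \ref{secGeneric}.

The distance between two probability measures $\nu,\nu'$ on $M$ is the supremum of $\int f\,d(\nu-\nu')$ over the $1$-Lipschitz functions $f$.
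It defines the weak$^*$ topology.
By the \emph{measure of a closed orbit} we mean its invariant probability measure.

\subsection{Moving measures}
\label{secMove}

We use the theorem on homeomorphic measures, due to Oxtoby and Ulam \cite{OU}; see \cite{Fa,AP} for topological manifolds.

\begin{thm}
\label{thmOU}
Let $m,m'$ be good measures on a compact connected manifold, possibly with boundary.
Suppose that they have the same total mass and vanish on the boundary.
Then there is a homeomorphism $h$, equal to the identity on the boundary, with $h_*m=m'$.
\end{thm}

\begin{cor}
\label{corEffros}
For every $\epsilon>0$, each good probability measure close enough to $\lambda$ is of the form $h_*\lambda$, with $h$ a homeomorphism of $M$ that is $\epsilon$-close to the identity.
\end{cor}

\begin{proof}
The good probability measures form a $G_\delta$ set, hence a Polish space.
The Polish group of homeomorphisms of $M$ acts continuously on it, and transitively by Theorem \ref{thmOU}.
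By the theorem of Effros \cite{Ef}, the map $h\mapsto h_*\lambda$ is open.
\end{proof}

\begin{lem}
\label{lemLocal}
Let $V$ be a connected manifold of dimension at least $2$.
Let $m,m'$ be good measures on $V$ with the same total mass, equal outside a compact set.
Let $x_1,\dots,x_p$ be distinct points of $V$, and likewise $y_1,\dots,y_p$.
Then there is a compactly supported homeomorphism $h$ with $h_*m=m'$ and $h(x_j)=y_j$.
\end{lem}

\begin{proof}
Let us first ignore the points.
By symmetry it is enough to carry $m$ to $m+\sigma$, where $\sigma=(m'-m)/2$.
Cover the support of $\sigma$ by the interiors of closed coordinate balls $B_1,\dots,B_q$.
We take these interiors with connected union, and the boundaries null for $m+m'$.

Split $\sigma$ by a partition of unity.
Then add and subtract multiples of $m$ restricted to the overlaps of the balls.
In this way $\sigma=\sum\sigma_l$, where $\sigma_l$ is carried by $B_l$, has total mass zero, and satisfies $\sigma_l\geq -Cm$ for some constant $C$.
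Take an integer $k>4qC$.
Starting from $m$, add $\sigma_1/k,\dots,\sigma_q/k$ in turn, and do this $k$ times.
Every intermediate measure is at least $m/4$, so it is good.
By Theorem \ref{thmOU}, each step is realized by a homeomorphism supported in one ball.

Let $h$ be the composition.
The points $h(x_j)$ and $y_j$ lie inside one coordinate ball with $m'$-null boundary.
By Theorem \ref{thmOU} we may assume that $m'$ is Lebesgue measure there.
The compactly supported volume preserving diffeomorphisms of an open ball are multiply transitive, and we compose $h$ with one of them.
\end{proof}

\begin{lem}
\label{lemShort}
Let $r\colon N\to S$ be a resolution of a cross section.
Let $A,B\subset S$ be compact with $A\subset\inte B$, and let $\delta>0$.
There is $\delta'>0$ with the following property.
Call a pair $(x,y)\in N\times N$ \emph{short} if $x=y$, or if $r(x)$ and $r(y)$ are $\delta'$-close points of $A$.
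Suppose that:
\begin{enumerate}
\item $m,m'$ are good measures on $N$ that are the two marginals of a measure carried by the short pairs,
\item $(x_j,y_j)$ are finitely many short pairs, with the $x_j$ distinct and the $y_j$ distinct.
\end{enumerate}
Then there is a homeomorphism $h$ of $N$, supported over $B$, such that $h_*m=m'$, $h(x_j)=y_j$, and $rh$ is $\delta$-close to $r$.
\end{lem}

\begin{proof}
Since $\dim S\leq n$ and $S$ is locally connected, $A$ is covered by finitely many connected open sets $V_a\subset B$ of diameter less than $\delta/(2n+2)$ that split into $n+1$ families of disjoint sets \cite{Os}.
Take compact sets $F_a\subset V_a$ whose interiors cover $A$.
Choose $\delta'$ so that any two $\delta'$-close points of $A$ lie in a common $F_a$.

Assign to each short pair off the diagonal, in a Borel way, an index $a$ such that both points lie over $F_a$.
This gives decompositions
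\[
 m=\gamma+\sum\alpha_a,\qquad m'=\gamma+\sum\beta_a,
\]
where $\alpha_a$ and $\beta_a$ have the same mass and are carried by $r^{-1}(F_a)$.
If $(x_j,y_j)$ has index $a$, choose a point $z_j$ over $V_a$.
We take the $z_j$ distinct from each other and from all the given points.

We go twice through the $n+1$ families.
For each $V_a$ in the current family we apply Lemma \ref{lemLocal} in the connected manifold $r^{-1}(V_a)$, so as to add $(\beta_a-\alpha_a)/2$ to the current measure.
In the first round we also move $x_j$ to $z_j$, and in the second $z_j$ to $y_j$, for the pairs of index $a$.
The other marked points are kept fixed.

The current measure is at least $m/2$ in the first round and at least $m'/2$ in the second, so it is always good.
Each point is moved at most $2n+2$ times, each time over a single $V_a$.
The composition is the required $h$.
\end{proof}

\subsection{Closed orbits}
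\label{secClosed}

A flow is \emph{nonwandering} if for every nonempty open set $U$ there are arbitrarily large $t$ with $\phi_t(U)\cap U\neq\emptyset$.
This holds if it preserves a good measure.

\begin{prop}
\label{propClose}
Let $\phi$ be a nonwandering flow satisfying \textup{(H)}, and let $\epsilon>0$.
For $j=1,\dots,k$ let $\nu_j$ be an invariant probability measure carried by a component $C_j$ of $O$; repetitions are allowed.
Then there is a tame flow $\psi$ with $O(\psi)=O$ and $D(\phi,\psi)<\epsilon$ such that:
\begin{enumerate}
\item $\psi$ preserves a good measure on $O$ that vanishes on every orbit,
\item $\psi$ has distinct closed orbits $\gamma_j\subset C_j$, where $\gamma_j$ is $\epsilon$-dense in $C_j$ and its measure is $\epsilon$-close to $\nu_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\delta_i$ from Theorem \ref{thmGlue}, for $\epsilon/3$.
Take $\delta_i'<\delta_i$ from Lemma \ref{lemShort}, for $r_i^+$, the sets $K_i^0\subset K_i$ and the number $\delta_i/2$.
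By Remark \ref{rmkGluing} there is a gluing $g^0$ of size less than $(\delta_i'/2)$ with $g^0_i=\kappa_i$ over $S_i\setminus K_i^0$.

\emph{Step 1: chains.}
Let $J=\bigcup\inte K_i^0$.
An \emph{arc} is an orbit segment of $\phi$ with both ends in $J$ and interior in $\Omega$.
A \emph{chain} is a finite sequence of arcs such that the end of each one and the start of the next are $\delta_i'/2$-close points of the same $S_i$.
If this also holds for the last arc and the first, the chain is a \emph{cycle}.
Any orbit segment with ends in $J$ becomes a chain when it is cut at its points in $\Sigma$.

Let $p\in J\cap S_i$ and $q\in J\cap S_l$.
We say that $p$ \emph{leads to} $q$ if some chain starts in $S_i$ at distance less than $\delta_i'/4$ from $p$, and ends in $S_l$ at distance less than $\delta_l'/4$ from $q$.
This relation is transitive.
As $\phi$ is nonwandering, $p$ leads to $p$, and then any two points of $J$ near $p$ lead to each other.

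Suppose that $q\in J$ is on the forward orbit of $p$.
Then $p$ leads to $q$.
Also $q$ leads to $p$, because some orbit starting near $p$ returns near $p$ after passing near $q$.

So the classes of points that lead to each other are open in $J$, and each orbit in $O$ meets exactly one class.
The orbits meeting a given class form an open set.
Therefore any two points of $J$ in the same component of $O$ lead to each other.
In particular every arc belongs to a cycle.

\emph{Step 2: well distributed cycles.}
By the ergodic and recurrence theorems, $\nu_j$ is close to a finite convex combination of limits of time averages along recurrent orbits in $C_j$.
Take a point of $J$ on each of these orbits.
A long segment from this point to a close return is a cycle, and its time average is close to the corresponding limit.

By Step 1 we can join these cycles by fixed chains that pass $\epsilon/3$-close to every point of $C_j$.
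Repeat each cycle many times, in the right proportions.
We obtain a cycle $c_j$ that is $\epsilon/3$-dense in $C_j$ and whose time average is $\epsilon/3$-close to $\nu_j$.

\emph{Step 3: lifts.}
A \emph{lift} of an arc from $S_i$ to $S_l$ is an orbit segment of $\hat\phi$ over its interior.
It has a departure point in $N_i^+$ and an arrival point in $N_l^-$.
All nearby departure points give lifts of nearby arcs.
So, after changing the arcs of $c_1,\dots,c_k$ slightly, we can choose pairwise disjoint lifts for all of them.

These lifts determine finitely many \emph{marked pairs} $(x,y)\in N_i^-\times N_i^+$, of two kinds.
In the first kind, $x$ is the arrival point of a lift and $y$ is the departure point of the next lift in its cycle.
In the second, a lift passes through $S_i\setminus\Sigma_i$, and $y=\kappa_i(x)$.
In both cases $(g_i^0(x),y)$ is a short pair in the sense of Lemma \ref{lemShort}.
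The first coordinates of the marked pairs are distinct, and so are the second ones.

\emph{Step 4: the measure.}
Take a dense sequence in $\hat\Omega$.
The $\hat\phi$-orbit of its $s$-th point is a lift of an arc.
Complete this arc to a cycle and lift the other arcs in any way.

For each lift in this cycle, take a nonatomic probability measure whose support is a small neighborhood of the departure point.
Integrate against it the time measures of the nearby lifts.
Let $\mu_s$ be the sum of the resulting measures over the cycle.
Choose $a_s>0$ so that $\mu=\sum a_s\mu_s$ is finite.

This measure has full support in $\hat\Omega$, and it is locally invariant off the sections $S_i$.
On the two halves of the $i$-th box it has the form $m_i^-\times dt$ and $m_i^+\times dt$, where $m_i^\pm$ are good measures on $N_i^\pm$.

The measure $m_i^-$ is a sum of arrival terms and passing terms.
Match each arrival term with the departure term of the next lift in its cycle, by the product measure.
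Match the passing terms through $\kappa_i$.
If the neighborhoods above are small enough, this shows that $(g_i^0)_*m_i^-$ and $m_i^+$ are the marginals of a measure carried by short pairs.

\emph{Step 5: the gluing.}
Lemma \ref{lemShort} gives homeomorphisms $h_i$ of $N_i^+$ such that $g_i=h_ig_i^0$ sends $m_i^-$ to $m_i^+$, and sends $x$ to $y$ for every marked pair.
Then $g$ is a gluing of size less than $(\delta_i)$.

The measure $\mu$ is invariant by $\phi^g$.
It vanishes on orbits because its transverse measures have no atoms.
The lifts of the arcs of $c_j$ fit together into a closed orbit of $\phi^g$.
Transporting everything by the homeomorphism $\Theta$ of Theorem \ref{thmGlue} finishes the proof.
\end{proof}

\subsection{Singular points}
\label{secSing}

Proposition \ref{propClose} does not join different components of $O$.
To join them we will remove some arcs, and these must miss most orbits.

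\begin{lem}
\label{lemGraph}
Let $\sigma$ be a closed subset of $\R\times\R^{n-1}$ that is homeomorphic to a subset of an interval.
For a compact interval $I$, the continuous maps $f\colon I\to\R^{n-1}$ whose graph misses $\sigma$ form an open and dense set.
\end{lem}

\begin{proof}
Openness is clear.
Every slice $\sigma_s=\{y:(s,y)\in\sigma\}$ is nowhere dense.
An interval contains only countably many disjoint arcs, so all but countably many slices are totally disconnected.
As $n-1\geq 2$, such a slice does not separate any ball.

Given $f$, cover $I$ by short open intervals, on each of which some constant close to $f$ has its graph outside $\sigma$.
In the overlap of two consecutive intervals choose $s$ with $\sigma_s$ totally disconnected.
Join the two constants by a short path that misses $\sigma_s$.
Running along this path in a very short interval around $s$, we obtain a graph that misses $\sigma$.
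\end{proof}

We also use the disc theorem, a consequence of the annulus theorem \cite{Mo,Ki,Q3}.
It says that, in a connected oriented manifold, a finite family of disjoint, locally flat, orientation preserving embeddings of a closed ball can be carried by a homeomorphism to any other such family of the same cardinality.

\begin{prop}
\label{propBridge}
Let $\phi$ be a tame flow preserving a good measure $\mu$ on $O$ that vanishes on every orbit.
Let $Y$ be a finite union of closed orbits, and let $\epsilon>0$.
Then there is a tame nonwandering flow $\psi$, equal to $\phi$ on $Y$, with $D(\phi,\psi)<\epsilon$.
Moreover, one component of $O(\psi)$ contains $Y$ and comes $\epsilon$-close to every point of $Z$.
\end{prop}

\begin{proof}
We may assume that $Z\neq\emptyset$.
Take $\rho<\epsilon/8$ such that $\dist(\phi_t(y),z)<\epsilon/8$ whenever $z\in Z$, $\dist(y,z)\leq\rho$ and $|t|\leq 1$.
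Cover $Z$ by finitely many open coordinate balls $U_a$ of diameter less than $\rho$, each meeting $Z$.

\emph{Step 1: the components to be joined.}
Some nonempty sets $U_a\cap U_b$, with $a=b$ allowed, may be contained in $Z$.
In each of them take a small closed ball, these balls being disjoint.
Replace the flow in each ball by a rotation around an axis of codimension two, with angular speed vanishing on the boundary.
Add to $\mu$ the Lebesgue measures of these balls.
The new flow $\phi'$ satisfies the hypotheses, and $D(\phi,\phi')<\rho$.
Its regular set $O'$ meets every nonempty $U_a\cap U_b$.

Say that two components of $O'$ are adjacent if they meet a common $U_a$.
The resulting graph is connected, since a partition of it would give a partition of $M$ into open sets.
Fix a finite connected subgraph.
We require that it contain the components meeting $Y$ and, for each $a$, a component meeting $U_a$.

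\emph{Step 2: dumbbells.}
Consider an edge of the subgraph, given by two components that meet $U_a$.
In each of them take a small flow box in $U_a\setminus Y$.
By Theorem \ref{thmOU} these boxes have coordinates in which the flow is vertical and $\mu$ is Lebesgue measure.
Take in them horizontal closed round discs $E,E'$ of the same radius, and short closed cylinders of the same height around these discs.
We do this for all edges, with all the cylinders disjoint from each other and from the frontiers of the $U_b$.

Now treat the edges one by one.
Remove from $U_a$ the set $Y$, the cylinders of the other edges and the arcs chosen previously.
What is left is connected, because closed sets of dimension one do not separate when $n\geq 3$.
By the disc theorem it contains a chart $\R^n$ in which both cylinders are standard, after reflecting one disc if necessary.
In this chart $E$ and $E'$ are horizontal round discs centered on the first axis, and the flow crosses them vertically.

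Join the rims of $E$ and $E'$ by the graph of a continuous map defined on the segment of the first axis between them, and vanishing at its ends.
Fix countably many flow boxes covering $O'$ and, in each one, a countable dense family of compact orbit segments.
By Lemma \ref{lemGraph} and the theorem of Baire, we can choose the open arc of the graph disjoint from all these segments.
Then, in any flow box, the orbit segments meeting this arc form a meager set.

After a shear of the chart, the arc is straight.
Let $\Delta$ be the union of $E$, $E'$ and the arc.
The sets $\Delta$ of the different edges are disjoint.
Choose disjoint open neighborhoods $B\subset U_a\setminus Y$ of them.

\emph{Step 3: the new orbits.}
Inside $B$, thicken $\Delta$ to a ball $P$, made of two short cylinders over the discs joined by a thin tube.
Collapsing $P$ onto $\Delta$ gives a homeomorphism from $M\setminus P$ to $M\setminus\Delta$, equal to the identity outside a compact subset of $B$.
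Under this collapse, the four open faces of the cylinders correspond to the two sides of the two open discs.
We use it to transport $\phi'$ to the complement of $P$.

Since $n\geq 3$, there are two disjoint tubes in $P$, copies of $\inte E\times[0,1]$, joining the lower face of each cylinder to the upper face of the other.
We take them compatible with the coordinates of the discs, and we let the flow run along them with unit speed.
Doing this for all edges, we obtain an open set $G\subset M$ with a local flow $\xi$ whose cross sections are manifolds.
The set $G$ consists of the transported $O'\setminus\bigcup\Delta$ and the tubes.

Removing the discs and the arcs does not disconnect any component of $O'$, and the tubes join the components along the edges.
So one component of $G$ contains $Y$ and comes $2\rho$-close to every point of $Z$.

We claim that $\xi$ is nonwandering.
Consider the abstract manifold obtained from $O'$ by removing the rims, cutting along the open discs and inserting the tubes, but keeping the open arcs.
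Its local flow preserves a finite measure of full support, namely $\mu$ plus Lebesgue measure on the tubes.
Almost every orbit avoids the rims, and so is complete.
By recurrence, each open set contains both ends of arbitrarily long orbit segments.
The nearby segments that meet the arcs form a meager set, so some of them lie in $G$.
This proves the claim.

\emph{Step 4: the time.}
In each $B$ take a compact set $Q$, such that outside the sets $Q$ we have $G=O'$ and $\xi=\phi'$.
Take an open set $B'\supset Q$ with closure in $B$.
Let $\eta$ be a majorant on $G$ smaller than the distance to $M\setminus G$, and smaller than all the numbers $\dist(Q,M\setminus B')$.

On a compact subset of $G$, an orbit needs a definite time to travel a given distance.
So there is a continuous speed function $f_0\colon G\to(0,1]$ whose time change of $\xi$ is complete and moves each $x$ by less than $\eta(x)$ in times $|t|\leq 1$.
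Let $\theta\colon M\to[0,1]$ be continuous, equal to $0$ on the sets $B'$ and to $1$ outside the sets $B$.
Define $\psi$ as the time change of $\xi$ with speed $\max\{f_0,\theta\}$, extended by the identity on $M\setminus G$.

Near a point of $M\setminus G$ lying in some $B'$, continuity follows from the choice of $f_0$.
The other points of $M\setminus G$ are singular for $\phi'$, and near them $\psi$ is a slowing down of $\phi'$.
So $\psi$ is a flow.
It is tame and nonwandering, and it equals $\phi$ on $Y$.
An orbit that meets $Q$ stays in $B$ for one unit of time, forward and backward.

Let $x\in M$ and $|t|\leq 1$.
If the $\psi$-segment from $x$ to $\psi_t(x)$ misses the closures of the sets $B$, then $\psi_t(x)=\phi'_t(x)$.
Otherwise let $y$ be its first point in one of them, and take $z\in Z$ with $\dist(y,z)\leq\rho$.
The set $\phi'_{[-1,1]}(y)$ contains $\phi_t'(x)$ and lies within $\epsilon/4$ of $z$.
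After $y$, the $\psi$-segment stays in this set until it meets some $Q$, and then it stays in the corresponding $B$.
Hence $\dist(\psi_t(x),\phi'_t(x))\leq\epsilon/2+\rho$, and $D(\phi,\psi)<\epsilon$.
\end{proof}

\subsection{Generic flows}
\label{secGeneric}

\begin{prop}
\label{propMany}
Let $\phi\in\F(M,\lambda)$ satisfy \textup{(H)}, and let $\epsilon>0$ and $k\geq 1$.
There is a tame flow $\psi$ with $D(\phi,\psi)<\epsilon$ that preserves a good measure on $M$ and has $k$ distinct closed orbits such that:
\begin{enumerate}
\item the measure of each one is $\epsilon$-close to $\lambda$,
\item the ratio of any two of the periods is irrational.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $O\neq\emptyset$.
Indeed, by Theorem \ref{thmOU}, the trivial flow is a limit of rotations in small balls that preserve $\lambda$.

Let $\rho>0$ be small.
Choose components $R_1,\dots,R_l$ of $O$ that carry all but a fraction $\rho$ of $\lambda(O)$.
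Apply Proposition \ref{propClose} to the normalized restrictions of $\lambda$ to them, and then Proposition \ref{propBridge} to the closed orbits obtained.
We get a tame nonwandering flow, $2\rho$-close to $\phi$.
One component of its regular set comes $\rho$-close to every point of $Z$.
This component carries an invariant probability measure $\nu$, a convex combination of the measures of those closed orbits.
As $\rho\to 0$, $\nu$ tends to $\lambda|_O/\lambda(O)$.

Apply Proposition \ref{propClose} again, to $k$ copies of $\nu$.
We obtain a tame flow $\psi'$ with $D(\phi,\psi')<3\rho$ and $k$ distinct closed orbits.
Their measures are $\rho$-close to $\nu$, and each of them comes $2\rho$-close to every point of $Z$.
The flow $\psi'$ preserves a good measure on $O(\psi')$.
Adding the restriction of $\lambda$ to $Z(\psi')$, we get a good invariant measure on $M$.

It remains to account for the mass of $Z$.
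Approximate $\lambda|_Z$ by a finite sum $\sum w_a\delta_{z_a}$ of the same mass, with $z_a\in Z$.
Consider one of the closed orbits, of period $T$.
For each $a$, slow down the flow in a tiny neighborhood of a point of this orbit near $z_a$, so as to add the time $Tw_a/\lambda(O)$.
We take these neighborhoods disjoint, away from the other $k-1$ orbits, and within $3\rho$ of $z_a$.
If $\rho$ is small, the new measure of the orbit is $\epsilon$-close to $\lambda$.
We do this for the $k$ orbits, and a further slight slowing down gives (2).

Let $\psi$ be the resulting flow.
Its speed relative to $\psi'$ is continuous and positive.
So it is tame, and dividing the invariant measure by the speed gives a good invariant measure.

The slight slowing down can be made as small as we wish, so we ignore it in estimating $D(\phi,\psi)$.
For $|t|\leq 1$ we have $\psi_t(x)=\psi'_s(x)$ with $s$ between $0$ and $t$.
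If $s\neq t$, the segment $\phi_{[-1,1]}(x)$ comes $6\rho$-close to a point $z\in Z$.
For small $\rho$ it then lies entirely near $z$, and so do $\phi_t(x)$ and $\psi'_s(x)$.
Hence $D(\phi,\psi)<\epsilon$.
\end{proof}

\begin{thm}
\label{main}
Let $M$ be a closed connected topological manifold of dimension $n\geq 3$, and let $\lambda$ be a good probability measure on $M$.
\begin{enumerate}
\item If $n\neq 4$, the weakly mixing flows form a dense $G_\delta$ subset of $\F(M,\lambda)$.
\item If $n=4$, the same holds in the closure of the set of tame flows of $\F(M,\lambda)$.
\end{enumerate}
In particular, the generic flow of these spaces is ergodic.
\end{thm}

\begin{proof}
Let $\F$ be the complete metric space in the statement.
For a continuous function $u$ on $M\times M$ define
\[
 I_u(\phi)=\inf_{T>0}\iint\left|\frac1T\int_0^Tu(\phi_t(x),\phi_t(y))\,dt-\iint u\,d\lambda\,d\lambda\right|d\lambda(x)\,d\lambda(y).
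\]
This function of $\phi$ is upper semicontinuous.
A flow is weakly mixing if and only if its square is ergodic.
This happens if and only if $I_u(\phi)=0$ for all $u$ in a countable dense set.
By the theorem of Baire, it is enough to show that the open set $\{I_u<\beta\}$ is dense in $\F$, for every $\beta>0$ and every $u$ with $|u|\leq 1$.

The flows satisfying (H) are dense in $\F$; let $\phi$ be one of them.
Take $k>12/\beta$ and a small $\epsilon>0$.
Let $\psi$ be given by Proposition \ref{propMany}.
Denote by $\gamma_1,\dots,\gamma_k$ its closed orbits, by $\nu_1,\dots,\nu_k$ their measures, and by $\mu$ a good invariant probability measure.
Put
\[
 \nu=\frac{1-\epsilon}k\sum_{j=1}^k\nu_j+\epsilon\mu.
\]
This is a good probability measure, invariant by $\psi$, and it tends to $\lambda$ as $\epsilon\to 0$.
By Corollary \ref{corEffros} we have $\nu=h_*\lambda$, where $h$ tends to the identity as $\epsilon\to 0$.
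The flow $\phi^*_t=h^{-1}\psi_th$ is tame and preserves $\lambda$, so it belongs to $\F$.
By the uniform continuity of $\phi$, it tends to $\phi$ as $\epsilon\to 0$.

Let $i\neq j$.
The periods of $\gamma_i$ and $\gamma_j$ have irrational ratio.
Hence, for $(x,y)\in h^{-1}(\gamma_i)\times h^{-1}(\gamma_j)$, the time average of $u$ under $\phi^*\times\phi^*$ converges to
\[
 \iint u(h^{-1}(x'),h^{-1}(y'))\,d\nu_i(x')\,d\nu_j(y').
\]
For small $\epsilon$ this number is within $\beta/2$ of $\iint u\,d\lambda\,d\lambda$.
The pairs lying in none of these products have $(\lambda\times\lambda)$-measure at most $1/k+2\epsilon$.
Therefore
\[
 I_u(\phi^*)\leq\beta/2+2(1/k+2\epsilon)<\beta
\]
if $\epsilon$ is small, and the theorem is proved.
\end{proof}

\begin{rmk}
The hypothesis $n\neq 4$ was used only through items (1)--(3) of Theorem \ref{thmTop}.
For $n=4$ the cross sections are homology $3$-manifolds, and the theorems of Quinn do not apply to them.
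We leave open whether, in that dimension, the tame flows are dense in $\F(M,\lambda)$.
\end{rmk}

\end{document}
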